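\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[Spherical averages on arithmetic lattices]{A pointwise ergodic theorem for the spheres of an arithmetic hyperbolic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A30, 11P55; Secondary 22E40, 42B25}
\keywords{Discrete spherical maximal function, pointwise ergodic theorem, arithmetic lattice, circle method}

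\begin{document}
\begin{abstract}
Let $\Gamma$ be a subgroup of finite index in the group of integral matrices of $\mathrm{SO}^0(Q)$, where $Q$ is an integral quadratic form of signature $(n,1)$ with $n\ge7$. For an arbitrary probability preserving action of $\Gamma$, we study the averages over the elements of exactly a given norm. We prove a maximal inequality and a pointwise ergodic theorem in $L^p$ for $p>1+\frac1{n-5}$. Both fail for $p<1+\frac1{n-2}$. This is a non-amenable counterpart of the theorems of Magyar--Stein--Wainger and Magyar on discrete spheres.
\end{abstract}

\maketitle

\section{Introduction}
Ergodic theorems for spheres go back to Stein's spherical maximal theorem in $\R^d$ \cite{Stein76} and its ergodic form, due to Jones \cite{Jones}. The subject has since grown in two directions.

The first is arithmetic, and builds on Bourgain's use of the circle method in ergodic theory \cite{Bourgain}. Magyar, Stein and Wainger \cite{MSW} showed that, for $d\ge5$, the maximal function of the spheres $\{x\in\Z^d:|x|^2=m\}$ is bounded on $\ell^p$ when $p>d/(d-2)$. Magyar \cite{Magyar} proved the corresponding pointwise ergodic theorem. The endpoint is treated in \cite{Ionescu} and \cite{Endpoint}, and the circle method has been carried over to nilpotent groups (see \cite{IMMS} and \cite{Nilpotent}).

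The second direction is non-amenable. Nevo \cite{Nevo} and Nevo and Stein \cite{NS} proved the pointwise ergodic theorem for spheres in the Lie group $\mathrm{SO}^0(n,1)$, $n\ge3$. For actions of a lattice in a semisimple group, Gorodnik and Nevo \cite{GN} proved it for balls, and hence for shells of fixed width.

The two directions meet in the following problem. Does the pointwise ergodic theorem hold, for actions of an arithmetic lattice, when one averages over the matrices of \emph{exactly} a given norm? As far as we know, this has been open for every such lattice, even for bounded functions. Here we solve it for the integral orthogonal groups of signature $(n,1)$ with $n\ge7$.

Let $Q$ be an integral symmetric matrix of signature $(n,1)$ and put $\ip xy=-x^tQy$. Let $\mathcal C$ be one of the two components of the cone $\ip xx>0$, and let $G$ be the identity component of $\mathrm{SO}(Q,\R)$. We take any subgroup $\Gamma$ of finite index in $G\cap\mathrm{GL}(n+1,\Z)$, not necessarily a congruence subgroup, and two vectors $z,w\in\mathcal C\cap\Z^{n+1}$. Set
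\begin{equation}\label{eq:spheres}
h(\gamma)=\ip z{\gamma w},\qquad \Sigma_m=\{\gamma\in\Gamma:h(\gamma)=m\}\qquad(m\in\mathbb N).
\end{equation}
Up to a constant factor, $h(\gamma)$ is the hyperbolic cosine of the distance between the points of hyperbolic space defined by $z$ and $\gamma w$. Thus the finite sets $\Sigma_m$ are the spheres of $\Gamma$. We call $m$ \emph{admissible} if the congruence $h(\gamma)\equiv m \pmod q$ has a solution $\gamma\in\Gamma$ for every $q$.

By an \emph{action} we always mean a measure preserving action of $\Gamma$ on a standard probability space $(\Omega,\mu)$. When $\Sigma_m\ne\emptyset$, let
\begin{equation}\label{eq:sigma}
\sigma_mf(\omega)=\frac1{|\Sigma_m|}\sum_{\gamma\in\Sigma_m}f(\gamma^{-1}\omega).
\end{equation}
We prove in Theorem~\ref{thm:main} that, for $n\ge7$ and every action,
\begin{equation}\label{eq:intro-max}
\Big\|\sup_m|\sigma_mf|\Big\|_p\le C_p\|f\|_p\qquad\text{for}\quad p>p_n:=1+\frac1{n-5}.
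\end{equation}
Moreover, for $f\in L^p$ with $p$ in this range,
\begin{equation}\label{eq:intro-limit}
\sigma_mf-\frac{\mathfrak S_mf}{\delta(m)}\longrightarrow0\qquad\text{almost everywhere}
\end{equation}
as $m\to\infty$ through admissible values. Here $\delta(m)$ is the local density of the equation $h(\gamma)=m$, and $\mathfrak S_m$ is an operator version of it, which only sees the congruence quotients of the action (see \eqref{eq:series}). If every principal congruence subgroup of $\Gamma$ acts ergodically, for example if the action is weakly mixing, then \eqref{eq:intro-limit} becomes
$$
\sigma_mf\longrightarrow\int_\Omega f\,d\mu\qquad\text{almost everywhere}.
$$
No spectral gap is assumed.

Both \eqref{eq:intro-max} and \eqref{eq:intro-limit} fail when $p<1+\frac1{n-2}$ (Remark~\ref{rmk:sharp}), so $p_n$ is within $O(n^{-2})$ of the critical exponent. We do not determine that exponent exactly, and we do not treat $n\le6$.

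A sphere $\Sigma_m$ contains a proportion of about $1/m$ of the ball that it bounds, which is exponentially small in the radius. So it cannot be compared with an average on $G$ in the manner of \cite{GN}. Nor can one transfer the problem to $\ell^p(\Gamma)$, as one does for $\Z^d$, since $\Gamma$ is not amenable.

Our principal tool is a maximal estimate for the operators
$$
f\longmapsto\sum_\gamma W(h(\gamma)/m)\,e^{2\pi i\theta h(\gamma)}\,f\circ\gamma^{-1},
$$
which is uniform over all actions and all scales (Proposition~\ref{prop:weyl}). To prove it, we cut the geodesic from $z$ to $\gamma w$ into four pieces. The piece next to $\gamma w$ gives cancellation through a large sieve inequality. Two other pieces spread the frequencies, one over the real directions and one over the residue classes. Only the remaining piece depends on $m$, and it is controlled by the maximal theorem for hyperbolic balls.

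The idea of obtaining a bilinear form by factoring the elements of a matrix group is due to Bourgain and Kontorovich \cite{BK1,BK2}, who used it for scalar sums. To go below $L^2$ we use a decomposition at the level of restricted weak type, as in \cite{Ionescu}. We also use the absorption argument of Kesler, Lacey and Mena \cite{KLM}, which rests on Bourgain's moment bounds for Ramanujan sums. These are combined with an incidence estimate for integral points on hyperplane sections of a hyperboloid (Lemma~\ref{lem:incidence}).

Section~2 collects the geometric facts and the known theorems on balls. Section~3 contains the estimate for exponential sums and Section~4 the incidence estimate. The maximal inequality is deduced in Section~5, and the main term is identified in Section~6. The main theorem is stated and proved in Section~7, and is followed by remarks and an example.

\section{Hyperbolic space and ball averages}
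From now on $n\ge7$. We write $e(t)=e^{2\pi it}$ and $\pi(\gamma)f=f\circ\gamma^{-1}$. Implied constants may depend on $Q,\Gamma,z,w$, on Lebesgue exponents and on $\eps>0$, but never on the action.

We use the model $\Hn=\{u\in\mathcal C:\ip uu=1\}$, in which $\cosh\dist(u,v)=\ip uv$. For $x\in\mathcal C$ let $\hat x=x/\ip xx^{1/2}\in\Hn$. Given $u\in\Hn$, there are linear coordinates $x=(x_0,x')\in\R\times\R^n$ with $u=(1,0)$ and $\ip xy=x_0y_0-x'\cdot y'$. We call them \emph{adapted to $u$}, and denote their Euclidean norm by $|x|_u$. Their Lebesgue measure does not depend on $u$. We have
$$
|\ip xy|\le|x|_u|y|_u,\qquad\text{and}\qquad \ip xu\le|x|_u\le\sqrt2\,\ip xu\quad\text{for }x\in\mathcal C.
$$

For $R\ge1$, the ball $D(u,R)=\{v\in\Hn:\ip uv\le R\}$ has volume $O(R^{n-1})$. The orbits $\Gamma\hat z$ and $\Gamma\hat w$ are uniformly separated and have finite stabilizers. Hence, uniformly in $u$,
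\begin{equation}\label{eq:count}
\#\{\gamma\in\Gamma:\ip{\gamma x}u\le R\}\ll R^{n-1}\qquad(x\in\{z,w\},\ R\ge1).
\end{equation}
Let $\mathcal F$ be a Dirichlet domain for the lattice $\Gamma$, with center $o$, and put $Y(u)=e^{\dist(o,u)}$. The part of a cusp at distance more than $s$ from $o$ has volume $O(e^{-(n-1)s})$, so
\begin{equation}\label{eq:cusp}
\int_{\mathcal F}Y(u)^2\,du<\infty .
\end{equation}

\begin{lemma}\label{lem:cut}
If $R_1,R_2\ge1$ and $u,u'\in\Hn$ satisfy $\ip u{u'}\le R_1R_2$, then $D(u,6R_1)\cap D(u',6R_2)$ contains a hyperbolic ball of radius one.
\end{lemma}
\begin{proof}
We have $\dist(u,u')\le\log(2R_1R_2)$. So some point of the segment $[u,u']$ is within $\log 2R_1$ of $u$ and within $\log R_2$ of $u'$. The unit ball about it has the required property, because $\cosh s\le e^s$ and $2e<6$.
\end{proof}

The next lemma is a form of the congruence modulo $q^2$ used by Sarnak and Xue \cite{SX}.

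\begin{lemma}\label{lem:sep}
Let $x\ne y$ be points of $\mathcal C\cap\Z^{n+1}$ with $\ip xx=\ip yy$ and $Qx\equiv Qy\pmod q$. Then $|x-y|_u\ge q/|\det Q|$ for every $u\in\Hn$.
\end{lemma}
\begin{proof}
The vector $x-y$ is orthogonal to $x+y\in\mathcal C$, so $\ip{x-y}{x-y}\ne0$. Also $(\det Q)(x-y)\in q\Z^{n+1}$. Therefore $|x-y|_u^2\ge|\ip{x-y}{x-y}|\ge q^2/(\det Q)^2$.
\end{proof}

Suppose that $\Gamma$ preserves a finite measure on a standard space $\Omega'$. A function $F$ on $\Omega'\times\Hn$ is \emph{invariant} if $F(\gamma\omega,\gamma u)=F(\omega,u)$ for all $\gamma\in\Gamma$. Its norm $\|F\|_p$ is then taken over $\Omega'\times\mathcal F$. Put
$$
\beta_RF(\omega,u)=R^{1-n}\int_{D(u,R)}F(\omega,v)\,dv,\qquad \beta^*F=\sup_{R\ge1}\beta_R|F|.
$$
For a function $f$ on $\Omega$, put
$$
B^*f=\sup_{X\ge1}X^{1-n}\sum_{h(\gamma)\le X}\pi(\gamma)|f|,
\qquad
c_\Gamma=\frac{\vol(S^{n-1})}{\vol(\mathcal F)\,\big(\ip zz\ip ww\big)^{(n-1)/2}}.
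$$
We shall use the following known results.

\begin{theorem}\label{thm:balls}
\textup{(i)} For $p>1$, we have $\|\beta^*F\|_p\ll\|F\|_p$ for invariant $F$, and $\|B^*f\|_p\ll\|f\|_p$.

\textup{(ii)} Let $f\in L^\infty(\Omega)$ and let $\mathbb E_1f$ be its conditional expectation on the $\Gamma$-invariant sets. Then, almost everywhere,
$$
\lim_{X\to\infty}X^{1-n}\sum_{h(\gamma)\le X}\pi(\gamma)f=\frac{c_\Gamma}{n-1}\,\mathbb E_1f .
$$
\end{theorem}

The first bound in (i) is the maximal inequality for balls of \cite{NS}, applied to the induced $G$-space $\Gamma\backslash(\Omega'\times G)$; see also \cite[Thm.~1.1]{BN}. Its constant is independent of the action, as one sees by taking disjoint unions of actions. For the second bound, let $F(\omega,u)$ be the sum of $|f(\gamma^{-1}\omega)|$ over the $\gamma$ with $\dist(u,\gamma\hat w)\le1$. Then $\|F\|_p\ll\|f\|_p$, and $B^*f(\omega)\ll\beta^*F(\omega,u)$ whenever $\dist(u,\hat z)\le1$. Part (ii) combines the lattice point theorem and the pointwise ergodic theorem for lattices \cite[\S\S1.3--1.4]{GN} with the ergodic decomposition.

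\section{Exponential sums over the lattice}
Until Section~7 we work with the operators
$$
A_mf=m^{2-n}\sum_{\gamma\in\Sigma_m}\pi(\gamma)f,\qquad A^*f=\sup_{m\ge1}A_m|f|.
$$
Fix a smooth function $W\ge0$ supported in $[\frac12,2]$ with $W(1)=1$, and set
$$
S_m(\theta)f=m^{1-n}\sum_{\gamma\in\Gamma}W\Big(\frac{h(\gamma)}m\Big)\,e(\theta h(\gamma))\,\pi(\gamma)f .
$$
Since $h$ takes integer values,
\begin{equation}\label{eq:circle}
A_mf=m\int_0^1e(-m\theta)\,S_m(\theta)f\,d\theta .
\end{equation}
For $T\ge1$ let $I_T=\{t\in\R:T\le1+|t|\le2T\}$. For a reduced fraction $a/q$ define
$$
S^*_{a,q,T}f=\sup_{m\ge(qT)^2/4}\Big(\int_{I_T}\Big|S_m\Big(\frac aq+\frac tm\Big)f\Big|^2dt\Big)^{1/2}.
$$
The symbol $\sum_a^*$ denotes a sum over the reduced classes modulo $q$.

\begin{proposition}\label{prop:weyl}
For all $q\in\mathbb N$, $T\ge1$ and $f\in L^2(\Omega)$,
$$
{\sum_a}^*\,\|S^*_{a,q,T}f\|_2^2\ll q^\eps\,(qT)^{3-n}\,\|f\|_2^2 .
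$$
\end{proposition}

\begin{proof}
Put $K=qT$. Since $|S_m(\theta)f|\ll B^*f$, Theorem~\ref{thm:balls} allows us to assume that $K$ exceeds a large constant.

\smallskip
\emph{Step 1: separation of variables.}
Let $m\ge K^2/4$, and put $X=m/K\ge K/4$ and $\eta=z/X$. Fix a smooth $\psi:\R\to[0,1]$ that is supported in $(\frac1{20},20)$ and equals $1$ on $[\frac1{10},10]$. The integral
$$
J=\int_{\Hn}\psi(\ip\eta u)\,\psi(\ip{\eta'}u)\,du,\qquad \eta'=\gamma w/K,
$$
depends only on $b=\ip\eta\eta$, $b'=\ip{\eta'}{\eta'}$ and $s=\ip\eta{\eta'}=h(\gamma)/m$. Here $b$ and $b'$ are $O(K^{-2})$ and do not depend on $\gamma$.

We claim that $J$ extends to a smooth positive function of $(b,b',s)$ near $\{0\}\times\{0\}\times[\frac14,4]$. Choose null vectors $e_\pm\in\overline{\mathcal C}$ with $\ip{e_+}{e_-}=1$. We may compute $J$ with the pair
$$
\eta=e_++\frac b2\,e_-,\qquad \eta'=\frac{b'}{2s'}\,e_++s'e_-,\qquad s'=\frac{s+\sqrt{s^2-bb'}}2,
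$$
which has the same Gram matrix. The integrand is then smooth in the parameters. It is supported in a fixed compact set, because $\eta+\eta'$ stays in a compact subset of $\mathcal C$. For $b=b'=0$ it equals $1$ near $u=(e_++e_-)/\sqrt2$. This proves the claim.

We return to $\eta=z/X$. By Fourier inversion, $W(s)=J\int_\R\phi(\tau)e(\tau s)\,d\tau$, where $\phi(\tau)\ll_j(1+|\tau|)^{-j}$ for every $j$, uniformly in $m$ and $K$. For $\xi\in(\Z/q\Z)^{n+1}$, $u\in\Hn$ and $\zeta\in\R^{n+1}$, define
\begin{equation}\label{eq:g}
g(\omega,\xi,u;\zeta)=K^{1-n}\sum_{\gamma\in\Gamma}\psi\Big(\frac{\ip{\gamma w}u}K\Big)\,e\Big(\frac{\ip{\xi+\zeta}{\gamma w}}q\Big)f(\gamma^{-1}\omega).
\end{equation}
This function does not depend on $m$, and it is invariant under the diagonal action of $\Gamma$ on its four arguments. We have
$$
\Big(\frac aq+\frac{t+\tau}m\Big)h(\gamma)=\frac1q\Big\langle az+\frac{t+\tau}T\,\eta,\ \gamma w\Big\rangle ,
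$$
and therefore
\begin{multline}\label{eq:factor}
S_m\Big(\frac aq+\frac tm\Big)f(\omega)\\
=X^{1-n}\int_{\Hn}\psi(\ip\eta u)\int_\R\phi(\tau)\,g\Big(\omega,az,u;\frac{t+\tau}T\eta\Big)\,d\tau\,du .
\end{multline}

As a function of $\zeta$, the sum $g$ has frequencies $\gamma w/q$ with $|\gamma w/q|_u\le30T$. It is thus reproduced by convolution with a fixed Schwartz function, dilated to scale $1/T$ in coordinates adapted to $u$. With $\rho_u(x)=(1+|x|_u)^{-n-4}$, this gives
$$
|g(\zeta_0)|\ll T^{n+1}\int_{\R^{n+1}}|g(\zeta)|\,\rho_u(T\zeta-T\zeta_0)\,d\zeta .
$$
In \eqref{eq:factor} we have $|\eta|_u\ll1$, so $\rho_u(x-\tau\eta)\ll(1+|\tau|)^{n+4}\rho_u(x)$. By the decay of $\phi$ and the Cauchy--Schwarz inequality, the squared modulus of the inner integral in \eqref{eq:factor} is
\begin{equation}\label{eq:inner}
\ll T^{n+1}\int_{\R^{n+1}}|g(\omega,az,u;\zeta)|^2\,\rho_u(T\zeta-t\eta)\,d\zeta .
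\end{equation}

\smallskip
\emph{Step 2: a majorant independent of $m$.}
Let $C=121\ip zz^{1/2}$. For $u,v\in\Hn$ put
\begin{gather*}
\mathcal T(u,v)=\{x\in\mathcal C:\tfrac1{20}<\ip xu<20,\ \ip xv<C/T\},\\
\Theta(u,v,\zeta)=\sup_{x\in\mathcal T(u,v)}\int_{I_T}\rho_u(T\zeta-tx)\,dt,
\end{gather*}
where an empty supremum is $0$. Define $F\ge0$ by
\begin{equation}\label{eq:F}
F(\omega,\xi,v)^2=T^2\int_{D(v,6T)}\int_{\R^{n+1}}|g(\omega,\xi,u;\zeta)|^2\,\Theta(u,v,\zeta)\,d\zeta\,du .
\end{equation}
This is an invariant function on $\Omega'\times\Hn$, where $\Omega'=\Omega\times(\Z/q\Z)^{n+1}$ carries the product of $\mu$ and counting measure.

Put $R=20X/T\ge5q$. If $\psi(\ip\eta u)\ne0$, then $\ip{\hat z}u\le RT$. By Lemma~\ref{lem:cut}, the set $D(\hat z,6R)\cap D(u,6T)$ then has volume $\gg1$, and $\eta\in\mathcal T(u,v)$ for each of its points $v$. We apply Minkowski's inequality to \eqref{eq:factor}, use \eqref{eq:inner}, and insert an integration over $v$. This shows that the $L^2(I_T)$-norm of \eqref{eq:factor} is
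$$
\ll X^{1-n}\int_{D(\hat z,6R)}\int_{D(v,6T)}\Big(T^{n+1}\int|g(\omega,az,u;\zeta)|^2\,\Theta(u,v,\zeta)\,d\zeta\Big)^{1/2}du\,dv .
$$
By the Cauchy--Schwarz inequality in $u$, this is $\ll\beta_{6R}F(\omega,az,\hat z)$. Lemma~\ref{lem:cut}, with $R_1=q$ and $R_2=6R/q$, gives $\beta_{6R}F\ll\beta_{6q}\beta^*F$. Taking the supremum over $m$, we obtain
\begin{equation}\label{eq:majorant}
S^*_{a,q,T}f(\omega)\ll\beta_{6q}\beta^*F(\omega,az,\hat z).
\end{equation}

\smallskip
\emph{Step 3: the sum over $a$.}
We square \eqref{eq:majorant}, apply the Cauchy--Schwarz inequality, and tile $\Hn$ by the sets $\gamma^{-1}\mathcal F$. The invariance of $\beta^*F$ gives
$$
{\sum_a}^*\|S^*_{a,q,T}f\|_2^2\ll q^{1-n}\int_{\mathcal F}\int_\Omega\ {\sum_a}^*\sum_{\gamma:\,\ip{\gamma\hat z}u\le6q}\beta^*F(\omega,a\gamma z,u)^2\,d\mu\,du .
$$
Fix $u$ and a class $\xi$. If $a\gamma z\equiv\xi\pmod q$, then $a^2\ip zz\equiv\ip\xi\xi\pmod q$. This leaves $O(q^\eps)$ reduced classes $a$. For each of them, the possible vectors $\gamma z$ are congruent modulo $q$ and satisfy $|\gamma z|_u\ll q$. By Lemma~\ref{lem:sep} there are $O(1)$ such $\gamma$. Theorem~\ref{thm:balls} now yields
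\begin{equation}\label{eq:step3}
{\sum_a}^*\|S^*_{a,q,T}f\|_2^2\ll q^{1-n+\eps}\,\|\beta^*F\|_2^2\ll q^{1-n+\eps}\,\|F\|_2^2 .
\end{equation}

\smallskip
\emph{Step 4: the norm of $F$.}
We first show that
\begin{equation}\label{eq:Theta}
\int_{D(u,6T)}\Theta(u,v,\zeta)\,dv\ll(1+|\zeta|_u)^{-n-2}.
\end{equation}
Let $r(v)$ be the infimum of $|T\zeta-tx|_u$ over $t\in I_T$ and $x\in\mathcal T(u,v)$. For these $x$ we have $|x|_u\asymp1$, so $\int_\R(1+|T\zeta-tx|_u)^{-2}dt\ll1$. Hence $\Theta(u,v,\zeta)\ll(1+r(v))^{-n-2}$. If $|\zeta|_u\ge120$, then $r(v)\ge T|\zeta|_u/2$ and \eqref{eq:Theta} follows. Otherwise it suffices to show that the integral is $O(1)$. This is clear for bounded $T$, so let $T$ be large.

In coordinates adapted to $u$, write $v=(\cosh s,\vartheta\sinh s)$ with $s\ge0$ and $\vartheta\in S^{n-1}$. Write $x\in\mathcal T(u,v)$ as $x_0(1,x^\flat)$, where $x_0\asymp1$ and $|x^\flat|<1$. Then
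$$
\ip xv=x_0\big(e^{-s}+(1-\vartheta\cdot x^\flat)\sinh s\big)\ll T^{-1}.
$$
Both terms are nonnegative. The first gives $\sinh s\gg T$, and the second then gives
$$
|\vartheta-x^\flat|^2\le2(1-\vartheta\cdot x^\flat)\ll T^{-2}.
$$
Suppose that $r\ge1$ and $r(v),r(\tilde v)<r$. There are $t,\tilde t\in I_T$, $x\in\mathcal T(u,v)$ and $\tilde x\in\mathcal T(u,\tilde v)$ with $|tx-\tilde t\tilde x|_u\le2r$. As $|tx_0|\gg T$, it follows that $|x^\flat-\tilde x^\flat|\ll r/T$, and so $|\vartheta-\tilde\vartheta|\ll r/T$. Thus the set $\{v\in D(u,6T):r(v)<r\}$ has volume $\ll T^{n-1}(r/T)^{n-1}=r^{n-1}$. Summing over dyadic $r$ proves \eqref{eq:Theta}.

By invariance, when we integrate \eqref{eq:F} over $\Omega'\times\mathcal F$ we may restrict $u$ to $\mathcal F$ instead of $v$. Hence
$$
\|F\|_2^2\ll T^2\int_{\mathcal F}\int_\Omega\sum_\xi\int_{\R^{n+1}}\frac{|g(\omega,\xi,u;\zeta)|^2}{(1+|\zeta|_u)^{n+2}}\,d\zeta\,d\mu\,du .
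$$
Write $g=\sum_{y\in\Gamma w}c_y\,e(\ip{\xi+\zeta}y/q)$, where $c_y=c_y(\omega,u)$. Orthogonality gives
$$
\sum_\xi|g|^2=q^{n+1}\sum_{k\in(\Z/q\Z)^{n+1}}\Big|\sum_{Qy\equiv k}c_y\,e(\ip\zeta{y/q})\Big|^2 .
$$
By Lemma~\ref{lem:sep}, the frequencies $y/q$ in each inner sum are $|\det Q|^{-1}$-separated for $|\cdot|_u$. By the large sieve inequality, the integral of the squared inner sum over any unit ball of $|\cdot|_u$ is $\ll\sum_{Qy\equiv k}|c_y|^2$. Finally, \eqref{eq:count} gives $\int_\Omega\sum_y|c_y|^2d\mu\ll K^{1-n}\|f\|_2^2$. We conclude that
$$
\|F\|_2^2\ll T^2q^{n+1}K^{1-n}\|f\|_2^2=q^{n-1}K^{3-n}\|f\|_2^2 .
$$
Together with \eqref{eq:step3}, this proves the proposition.
\end{proof}

For $L\ge1$, let $\mathfrak M(m,L)\subset\R/\Z$ be the set of points $a/q+t/m$ with $(a,q)=1$, $q\le L$ and $q|t|\le L/2$. Define
$$
E_Lf=\sum_{\substack{q\ge1,\ T\in\{1,2,4,\dots\}\\ qT\ge L/4}}(2T)^{1/2}\,{\sum_a}^*S^*_{a,q,T}f .
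$$

\begin{corollary}\label{cor:minor}
We have $\|E_Lf\|_2\ll L^{(6-n)/2+\eps}\|f\|_2$ and, for every $m\geq 1$,
\begin{equation}\label{eq:minor}
m\int_{(\R/\Z)\smallsetminus\mathfrak M(m,L)}|S_m(\theta)f|\,d\theta\le E_Lf .
\end{equation}
Furthermore, $|\Sigma_m|\ll m^{n-2}$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:weyl} and the Cauchy--Schwarz inequality in $a$, the term of $E_Lf$ indexed by $(q,T)$ has norm $\ll(qT)^{(4-n)/2+\eps}\|f\|_2$. Since $n\ge7$, the sum over $q\ge L/(4T)$ is $\ll T^{-1}L^{(6-n)/2+\eps}\|f\|_2$. This is summable over dyadic $T$.

By Dirichlet's theorem, every $\theta$ has the form $a/q+t/m$ with $(a,q)=1$, $q\le\sqrt m$ and $q|t|\le\sqrt m$. Choose a dyadic $T$ with $t\in I_T$. Then $qT\le2\sqrt m$, so $m$ occurs in the supremum defining $S^*_{a,q,T}$. If $\theta\notin\mathfrak M(m,L)$, then $q(1+|t|)>L/2$, and so $qT\ge L/4$. As $I_T$ has measure $2T$, the Cauchy--Schwarz inequality gives \eqref{eq:minor}.

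The same argument on the whole circle gives $|A_mf|\le E_1f$. Applied to the action on one point, this is the bound for $|\Sigma_m|$.
\end{proof}

\section{Hyperplane sections of the hyperboloid}
In this section we bound the maximal function over $m\le M$ for an exponent close to $1$, at the cost of a small power of $M$. We use a theorem of Katznelson \cite{Katznelson}: for $1\le j<n$ and $R\ge2$, the number of $n\times n$ integral matrices of rank at most $j$ with entries in $[-R,R]$ is $O(R^{nj}\log R)$.

\begin{lemma}\label{lem:incidence}
Let $R\ge2$ and $u\in\Hn$, and put
$$
\mathcal X=\{\alpha\in\Gamma:\ip{\alpha z}u\le R\},\qquad \mathcal Y=\{y\in\Gamma w:\ip yu\le R^n\}.
$$
Given any integers $m_\alpha$, let $N(y)=\#\{\alpha\in\mathcal X:\ip{\alpha z}y=m_\alpha\}$. Then
$$
\sum_{y\in\mathcal Y}N(y)^n\ll Y(u)^{n+2}\,R^{n(n-1)+\eps}.
$$
\end{lemma}
\begin{proof}
Write $Y=Y(u)$. An element of $G$ taking $o$ to $u$ has singular values $Y,1,\dots,1,Y^{-1}$ for the norm $|\cdot|_o$. So the vectors $\alpha z$ with $\alpha\in\mathcal X$ lie in $O(Y)$ coordinate cubes of side $R$. Likewise $\mathcal Y$ lies in $O(Y)$ coordinate cubes of side $R^n$, and its points have coordinates $O(YR^n)$.

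The sum to be estimated counts the tuples $(\alpha_1,\dots,\alpha_n,y)\in\mathcal X^n\times\mathcal Y$ such that $\ip{\alpha_iz}y=m_{\alpha_i}$ for all $i$. We sort them by the rank $j\geq1$ of $\alpha_1z,\dots,\alpha_nz$. For fixed $\alpha_1,\dots,\alpha_n$, the points $y$ lie in an affine subspace $\Pi$ of dimension $n+1-j$. The form is definite on the direction of $\Pi$, which is orthogonal to $\alpha_1z\in\mathcal C$.

If $j=n$, there are at most two points $y$. By \eqref{eq:count}, these tuples contribute $O(R^{n(n-1)})$.

Let $j<n$. We first count the points $y$. In each cube, we fix $n-1-j$ coordinates that are independent on $\Pi$. This covers $\Pi\cap\mathcal Y$ by $O(YR^{n(n-1-j)})$ affine planes, in each of which the points lie on an ellipse. Suppose that such a plane contains three points of $\mathcal Y$. They are not collinear, so the integral points of the plane form an affine lattice with an origin and a basis of size $O(YR^n)$. In this basis, completing the square turns $\ip yy=\ip ww$ into an equation $U^2+\Delta V^2=k$ in integers, with $\Delta\ge1$ and $0\le k\le(YR)^{O(1)}$. The divisor bound gives $O((YR)^\eps)$ solutions, uniformly in $\Delta$. Therefore
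\begin{equation}\label{eq:ycount}
\#(\Pi\cap\mathcal Y)\ll Y^2R^{n(n-1-j)+\eps}.
\end{equation}

Next we count the tuples $(\alpha_i)$ of rank $j$. Delete the last coordinate of each $\alpha_iz$. A line meets the quadric $\ip xx=\ip zz$ in at most two points, so this map has fibers of bounded size. Its values are $n\times n$ integral matrices of rank at most $j$, each row of which lies in one of $O(Y)$ cubes of side $R$.

Fix a cube for each row. When all rows but one are given, the values of the remaining row for which the rank is at most $j$ form a subgroup of $\Z^n$ or the empty set. A subgroup has no more points in a cube of side $R$ than in $[-R,R]^n$. So we may replace the cubes by $[-R,R]^n$, one at a time, without decreasing the count. By Katznelson's theorem, there are $O(Y^nR^{nj}\log R)$ tuples. Multiplying by \eqref{eq:ycount} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:small}
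Let $r=n/(n-1)$. For $M\ge1$, $\lambda>0$ and $f\ge0$,
$$
\mu\Big\{\sup_{m\le M}A_mf>\lambda\Big\}\ll\Big(\frac{M^{2/(n+1)+\eps}\,\|f\|_r}\lambda\Big)^r .
$$
\end{proposition}
\begin{proof}
Let $m(\omega)\in(M/2,M]$ be a measurable choice of integers. Take $R=CM^{1/(n+1)}$ with $C$ a large constant. If $h(\gamma)\le M$, then Lemma~\ref{lem:cut} shows that the set of $u$ with $\ip zu\le R$ and $\ip{\gamma w}u\le R^n$ has volume $\gg1$. We insert an integration over this set in $\int_\Omega A_{m(\omega)}f(\omega)\,d\mu$. On the tile $\alpha^{-1}\mathcal F$ we replace $(u,\gamma,\omega)$ by $(\alpha^{-1}u,\alpha^{-1}\gamma,\alpha^{-1}\omega)$. The result is
$$
\int_\Omega A_{m(\omega)}f(\omega)\,d\mu\ll M^{2-n}\int_{\mathcal F}\int_\Omega\ \sum_{\gamma:\,\gamma w\in\mathcal Y}f(\gamma^{-1}\omega)\,N(\gamma w)\,d\mu\,du,
$$
where $\mathcal Y$ and $N$ are as in Lemma~\ref{lem:incidence}, with $m_\alpha=m(\alpha^{-1}\omega)$.

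By H\"older's inequality, \eqref{eq:count} and that lemma, the integral over $\Omega$ on the right is $\ll Y(u)^2R^{n(n-1)+\eps}\|f\|_r$. Note that $2-n+\frac{n(n-1)}{n+1}=\frac2{n+1}$. Using \eqref{eq:cusp} and summing over dyadic ranges, we find that $Uf=\sup_{m\le M}A_mf$ satisfies
\begin{equation}\label{eq:L1}
\|Uf\|_1\ll M^{2/(n+1)+\eps}\|f\|_r
\end{equation}
in every action.

To pass to a weak type bound we use independent copies, in the spirit of \cite{Stein61}. Suppose that $\kappa=\mu\{Uf>\lambda\}$ is positive, and let $k=\lceil1/\kappa\rceil$. For the diagonal action on $\Omega^k$, the function $\tilde f(\omega_1,\dots,\omega_k)=\max_if(\omega_i)$ has $\|\tilde f\|_r^r\le k\|f\|_r^r$. Also $U\tilde f\ge\max_iUf(\omega_i)$, which exceeds $\lambda$ with probability $1-(1-\kappa)^k\ge\frac12$. Thus \eqref{eq:L1} gives $\lambda\ll M^{2/(n+1)+\eps}\kappa^{-1/r}\|f\|_r$, as required.
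\end{proof}

\section{The maximal inequality}

\begin{proposition}\label{prop:max}
If $p>p_n$, then $\|A^*f\|_p\ll\|f\|_p$.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:minor}, $A^*$ is bounded on $L^\infty$. By the Marcinkiewicz theorem for restricted weak type, it is enough to prove that
\begin{equation}\label{eq:rwt}
\mu\{A^*f>\lambda\}\ll\lambda^{-p}\mu(Z)
\end{equation}
for every $p>p_n$, when $f$ is the indicator function of a set $Z$ and $0<\lambda\le1$.

Let $L\ge1$ and $m\ge4L^2$. Fix a smooth even function $\chi:\R\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Put
$$
\Phi(\theta)=\sum_{q\le L}\ \sum_{a\in\Z,\ (a,q)=1}\chi\Big(\frac{qm}L\Big(\theta-\frac aq\Big)\Big).
$$
The terms have disjoint supports, so $0\le\Phi\le1$, and $\Phi=1$ on $\mathfrak M(m,L)$. In terms of the Ramanujan sums $c_q(k)=\sum_a^*e(ak/q)$, we have
$$
\Lambda(k):=m\int_0^1\Phi(\theta)e(k\theta)\,d\theta=L\sum_{q\le L}\frac{c_q(k)}q\,\widehat\chi\Big(\frac{Lk}{qm}\Big).
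$$
Since $|\widehat\chi|\le2$ and $|c_q(k)|\le(q,k)$, it follows that
$$
|\Lambda(0)|\le2L^2\le m/2,\qquad |\Lambda(k)|\ll L^{1+\eps}d_L(k),
$$
where $d_L(k)$ is the number of positive divisors of $k$ not exceeding $L$. From \eqref{eq:circle} and \eqref{eq:minor} we get
\begin{equation}\label{eq:absorb}
A_mf\le E_Lf+\tfrac12A_mf+O\Big(L^{1+\eps}m^{1-n}\sum_{0<|h(\gamma)-m|\le m}d_L(h(\gamma)-m)\,\pi(\gamma)f\Big).
\end{equation}
The term $\frac12A_mf$ comes from $k=0$. As in \cite{KLM}, we absorb it in the left-hand side.

For a fixed integer $j\ge2$,
$$
\frac1m\sum_{0<|k|\le m}d_L(k)^j\le\sum_{d_1,\dots,d_j\le L}\frac2{\operatorname{lcm}(d_1,\dots,d_j)}\ll_jL^\eps .
$$
Recall that $|\Sigma_{m+k}|\ll m^{n-2}$ for $|k|\le m$, and that $f$ is an indicator function. By H\"older's inequality, the last term of \eqref{eq:absorb} is $\ll L^{1+2\eps}(B^*f)^{1-1/j}$. Consequently, for every $L\ge1$,
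$$
A^*f\le\sup_{m\le4L^2}A_mf+2E_Lf+O\big(L^{1+2\eps}(B^*f)^{1-1/j}\big).
$$

We estimate the three terms by Proposition~\ref{prop:small}, Corollary~\ref{cor:minor} and Theorem~\ref{thm:balls}(i), the last with an exponent close to $1$. Taking $j$ large and renaming $\eps$, we obtain
$$
\mu\{A^*f>\lambda\}\ll\Big(\frac L\lambda\Big)^\eps\bigg(\Big(\frac{L^{4/(n+1)}}\lambda\Big)^{n/(n-1)}+\frac{L^{6-n}}{\lambda^2}+\frac L\lambda\bigg)\mu(Z).
$$
Choose $L=\lambda^{-1/(n-5)}$. The second and third terms in the bracket are then both $\lambda^{-p_n}$. In the first, the exponent of $\lambda^{-1}$ is
$$
1+\frac1{n-1}+\frac{4n}{(n+1)(n-1)(n-5)}<1+\frac1{n-1}+\frac4{(n-1)(n-5)}=p_n .
$$
This proves \eqref{eq:rwt}.
\end{proof}

\section{The local density}
We now identify the main term of $A_mf$. Let $\Gamma(q)$ be the kernel of reduction modulo $q$ in $\Gamma$, and let $\Gamma_q=\Gamma/\Gamma(q)$. Denote by $\mathbb E_q$ the conditional expectation on the $\Gamma(q)$-invariant sets. The role of Gauss sums is played by the operators
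$$
P_{a/q}f=\frac1{|\Gamma_q|}\sum_{\gamma\in\Gamma_q}e\Big(\frac{ah(\gamma)}q\Big)\,\pi(\gamma)\mathbb E_qf .
$$
If $q\mid q'$, the average of $\pi(\gamma)\mathbb E_{q'}$ over $\Gamma(q)/\Gamma(q')$ is $\mathbb E_q$. So $P_{a/q}$ depends only on the number $a/q$ modulo $1$. Put $\widetilde W(t)=\int_0^\infty W(s)e(ts)s^{n-2}\,ds$.

\begin{lemma}\label{lem:major}
Let $f\in L^\infty(\Omega)$. Outside a null set, for all $a/q$ and all $t\in\R$,
$$
\lim_{m\to\infty}S_m\Big(\frac aq+\frac tm\Big)f=c_\Gamma\,\widetilde W(t)\,P_{a/q}f .
$$
Moreover,
\begin{equation}\label{eq:gauss}
{\sum_a}^*\,\|P_{a/q}f\|_2\ll q^{(4-n)/2+\eps}\,\|f\|_2 .
\end{equation}
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:balls}(ii) to the diagonal action on $\Omega\times\Gamma_q$ and the function $(\omega,\alpha)\mapsto f(\omega)\,e(ah(\alpha^{-1})/q)$. On the fiber $\alpha=1$, this gives
$$
X^{1-n}\sum_{h(\gamma)\le X}e\Big(\frac{ah(\gamma)}q\Big)\pi(\gamma)f\longrightarrow\frac{c_\Gamma}{n-1}\,P_{a/q}f
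$$
almost everywhere. The first assertion follows by partial summation. Since $\widetilde W(0)>0$, it implies that $|P_{a/q}f|\ll S^*_{a,q,1}f$. Proposition~\ref{prop:weyl} and the Cauchy--Schwarz inequality then give \eqref{eq:gauss}.
\end{proof}

By \eqref{eq:gauss}, the sum $\sum_q\sum_a^*|P_{a/q}f|$ is finite almost everywhere. For bounded $f$ we may therefore define
\begin{equation}\label{eq:series}
\begin{split}
\mathfrak S_mf&=\sum_{q\ge1}{\sum_a}^*e\Big(-\frac{am}q\Big)P_{a/q}f\\
&=\lim_{k\to\infty}\frac{k!}{|\Gamma_{k!}|}\sum_{\substack{\gamma\in\Gamma_{k!}\\ h(\gamma)\equiv m\bmod k!}}\pi(\gamma)\mathbb E_{k!}f .
\end{split}
\end{equation}
The expression under the limit is the partial sum of the series over $q\mid k!$. The \emph{local density} is the number $\delta(m)=\mathfrak S_m1$.

\begin{proposition}\label{prop:bounded}
If $f\in L^\infty(\Omega)$, then $A_mf-c_\Gamma\mathfrak S_mf\to0$ almost everywhere as $m\to\infty$.
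\end{proposition}
\begin{proof}
Fix $L\in\mathbb N$. For large $m$, the arcs $\{a/q+t/m:|t|\le L\}$ with $q\le L$ are disjoint and cover $\mathfrak M(m,L)$. By \eqref{eq:circle} and \eqref{eq:minor},
$$
\Big|A_mf-\sum_{q\le L}{\sum_a}^*e\Big(-\frac{am}q\Big)\int_{-L}^Le(-t)\,S_m\Big(\frac aq+\frac tm\Big)f\,dt\Big|\le E_Lf .
$$
By Lemma~\ref{lem:major} and dominated convergence, each integral tends to $c_\Gamma w_LP_{a/q}f$, where $w_L=\int_{-L}^Le(-t)\widetilde W(t)\,dt$. Thus $\limsup_m|A_mf-c_\Gamma\mathfrak S_mf|$ is at most
$$
E_Lf+c_\Gamma|w_L-1|\sum_{q\le L}{\sum_a}^*|P_{a/q}f|+c_\Gamma\sum_{q>L}{\sum_a}^*|P_{a/q}f| .
$$
Fourier inversion gives $w_L\to W(1)=1$. By Corollary~\ref{cor:minor} and \eqref{eq:gauss}, the displayed function tends to $0$ in $L^2$ as $L\to\infty$.
\end{proof}

\begin{lemma}\label{lem:density}
The admissible integers form a nonempty union of residue classes modulo some $q_0$, and $\delta(m)\gg1$ for admissible $m$.
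\end{lemma}
\begin{proof}
Let $\overline\Gamma$ be the closure of $\Gamma$ in $\mathrm{GL}(n+1,\widehat\Z)$, and let $\nu$ be the invariant probability measure on $\mathcal O=\overline\Gamma w$. Then $m$ is admissible if and only if $m\in\ip z{\mathcal O}$, and
\begin{equation}\label{eq:delta}
\delta(m)=\lim_{k\to\infty}k!\;\nu\{y:\ip zy\equiv m\bmod k!\}.
\end{equation}
For a prime $\ell$, put $V_\ell=\{y\in\Z_\ell^{n+1}:\ip yy=\ip ww\}$.

By strong approximation for the spin group \cite[Thm.~7.12]{PR}, the group $\overline\Gamma$ contains the image of a product $\prod_\ell U_\ell$ of compact open subgroups $U_\ell\subset\mathrm{Spin}(Q,\mathbb Q_\ell)$, with $U_\ell=\mathrm{Spin}(Q,\Z_\ell)$ for almost all $\ell$. The orbits of $U_\ell$ on $V_\ell$ are open. For almost all $\ell$ there is only one orbit, by the theorems of Lang and Hensel. Hence, for any large enough finite set $\mathcal P$ of primes,
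$$
\mathcal O=\mathcal O_{\mathcal P}\times\prod_{\ell\notin\mathcal P}V_\ell,\qquad \nu=\nu_{\mathcal P}\times\prod_{\ell\notin\mathcal P}\nu_\ell .
$$
Here $\mathcal O_{\mathcal P}$ is a finite union of open orbits in $\prod_{\ell\in\mathcal P}V_\ell$. On each of them, $\nu_{\mathcal P}$ is a positive multiple of the product of the invariant volume elements.

The expression under the limit in \eqref{eq:delta} factors accordingly. If $\ell\notin\mathcal P$ and $\ell^j\,\|\,k!$, the factor at $\ell$ is
$$
\sum_{q\mid\ell^j}{\sum_a}^*e(-am/q)\,P_{a/q}1=1+O(\ell^{-5/4}),
$$
by \eqref{eq:gauss}. After enlarging $\mathcal P$, these factors are all positive and their product is at least $\frac12$. In particular, $m$ is admissible if and only if $m\in\ip z{\mathcal O_{\mathcal P}}$.

Now let $\ell\in\mathcal P$. The function $y\mapsto\ip zy$ is a submersion on $V_\ell$, except at multiples of $z$. The space $z^\perp$ has dimension $n\ge5$, so it contains a nonzero isotropic vector $x$ over $\mathbb Q_\ell$. If $y\in V_\ell$ is a multiple of $z$, then for small $s\ne0$ the point $y+sx$ lies in $V_\ell$, is regular, and gives the same value.

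Therefore every element of $\ip z{\mathcal O_{\mathcal P}}\subset\prod_{\ell\in\mathcal P}\Z_\ell$ is attained at a point of $\mathcal O_{\mathcal P}$ that is regular in each factor. By the implicit function theorem, it has a neighborhood on which the image of $\nu_{\mathcal P}$ dominates a positive multiple of Haar measure. So the compact set $\ip z{\mathcal O_{\mathcal P}}$ is open, and one positive multiple serves on all of it. This proves both assertions.
\end{proof}

\section{Main theorem}
We now combine the results of Sections~5 and~6. Recall that $\Sigma_m$ and $\sigma_m$ are defined in \eqref{eq:spheres} and \eqref{eq:sigma}, that $\mathfrak S_m$ is defined in \eqref{eq:series}, and that $\delta(m)=\mathfrak S_m1$.

\begin{theorem}\label{thm:main}
Let $Q$ be an integral symmetric matrix of signature $(n,1)$ with $n\ge7$. Let $\Gamma$ have finite index in $G\cap\mathrm{GL}(n+1,\Z)$, and let $z,w\in\mathcal C\cap\Z^{n+1}$. Then $\Sigma_m$ is nonempty for all large admissible $m$. Moreover, if
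$$
1+\frac1{n-5}<p<\infty,
$$
then the following hold for every action of $\Gamma$ on $(\Omega,\mu)$ and every $f\in L^p(\Omega)$.
\begin{enumerate}
\item[(i)] We have $\|\sup_m|\sigma_mf|\,\|_p\le C_p\|f\|_p$, where the supremum is over all $m$ with $\Sigma_m\ne\emptyset$ and $C_p$ is independent of the action.
\item[(ii)] The operators $\mathfrak S_m$ extend continuously to $L^p(\Omega)$. As $m\to\infty$ through admissible values, $\sigma_mf-\delta(m)^{-1}\mathfrak S_mf\to0$ almost everywhere and in $L^p$.
\item[(iii)] If every $\Gamma(q)$ acts ergodically, then $\sigma_mf\to\int_\Omega f\,d\mu$ almost everywhere and in $L^p$, as $m\to\infty$ through admissible values.
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition~\ref{prop:bounded} with $f=1$ gives
\begin{equation}\label{eq:size}
|\Sigma_m|=\big(c_\Gamma\,\delta(m)+o(1)\big)\,m^{n-2}.
\end{equation}
By Lemma~\ref{lem:density}, $\Sigma_m$ is nonempty for all large admissible $m$. Since $m$ is admissible whenever $\Sigma_m\neq\emptyset$, every nonempty sphere has $|\Sigma_m|\gg m^{n-2}$. So (i) follows from Proposition~\ref{prop:max}.

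Let $f$ be bounded. The series \eqref{eq:series} converges absolutely, so $\mathfrak S_{m+k!}f\to\mathfrak S_mf$ almost everywhere as $k\to\infty$. By Proposition~\ref{prop:bounded}, $c_\Gamma\mathfrak S_mf=\lim_kA_{m+k!}f$. Therefore $c_\Gamma\sup_m|\mathfrak S_mf|\le A^*f$. It follows that the $\mathfrak S_m$ extend to $L^p$ and satisfy a maximal inequality there.

Consequently the operators $\sigma_m-\delta(m)^{-1}\mathfrak S_m$ satisfy a maximal inequality on $L^p$. The set of $f$ for which they tend to $0$ almost everywhere is thus closed in $L^p$. It contains $L^\infty$, by Proposition~\ref{prop:bounded}, Lemma~\ref{lem:density} and \eqref{eq:size}, so it is all of $L^p$. Norm convergence follows by domination. This proves (ii).

Under the hypothesis of (iii), $\mathbb E_qf=\int f\,d\mu$ for every $q$. Then $\mathfrak S_mf=\delta(m)\int f\,d\mu$, and (iii) is a special case of (ii).
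\end{proof}

\begin{remark}\label{rmk:sharp}
The theorem is false for $p<1+\frac1{n-2}$. Let $\Gamma$ act by shifts on $[0,1]^\Gamma$ with the product of Lebesgue measures. This action is mixing. Put $f(\omega)=\omega_1^{-(n-2)/(n-1)}$, where $\omega_1$ is the coordinate at the identity. Then $f\in L^p$ for all $p<1+\frac1{n-2}$.

For fixed $C\geq1$, the events $\{\pi(\gamma)f>Ch(\gamma)^{n-2}\}$ are independent, and their probabilities are proportional to $h(\gamma)^{1-n}$. The sum of these probabilities diverges, by Theorem~\ref{thm:balls}(ii) with $f=1$. Since $|\Sigma_m|\ll m^{n-2}$, the Borel--Cantelli lemma gives $\limsup_m\sigma_mf=\infty$ almost everywhere.
\end{remark}

\begin{remark}
Ergodicity of $\Gamma$ alone does not suffice in (iii). Take $\Omega=\Gamma_q$, with $q>1$ prime to $q_0$, and $f(\alpha)=e(h(\alpha^{-1})/q)$. At the identity, $\sigma_mf$ equals $e(m/q)$, which has no limit along admissible $m$. On the other hand, (ii) and \eqref{eq:series} show that in every action $\sigma_mf$ converges almost everywhere along any sequence of admissible $m\to\infty$ that converges in $\widehat\Z$.
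\end{remark}

\begin{example}
Let $Q=\operatorname{diag}(1,\dots,1,-1)$, let $z=w$ be the last standard basis vector, and let $\Gamma$ be the full group of integral matrices in $\mathrm{SO}^0(n,1)$. Then $h(\gamma)=\gamma_{n+1,n+1}$, and
$$
\Sigma_m=\Big\{\gamma\in\Gamma:\sum_{i,j}\gamma_{ij}^2=4m^2+n-3\Big\}.
$$
Every $\Sigma_m$ is nonempty. Indeed, write $m^2-1=y_1^2+\dots+y_4^2$. The orthogonal complement of $(y_1,\dots,y_4,m)$ in $\Z^{4,1}$ is a positive definite unimodular lattice of rank four, hence is isometric to $\Z^4$. So this vector is the last column of an integral matrix in $\mathrm{SO}^0(4,1)\subset\mathrm{SO}^0(n,1)$.

Consider the linear action of $\Gamma$ on $\mathbb T^{n+1}$. Every subgroup of finite index is ergodic, because its orbits on the nontrivial characters are infinite. Thus, for $n\ge7$, $p>1+\frac1{n-5}$ and $f\in L^p(\mathbb T^{n+1})$, Theorem~\ref{thm:main} gives
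$$
\lim_{m\to\infty}\frac1{|\Sigma_m|}\sum_{\gamma\in\Sigma_m}f(\gamma^{-1}x)=\int_{\mathbb T^{n+1}}f
\qquad\text{for almost every }x .
$$
\end{example}

\end{document}
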